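\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\BB{{\mathfrak B}}
\def\AA{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\JJ{{\mathcal J}}
\def\NN{{\mathcal N}}
\def\SS{{\mathcal S}}
\def\WW{{\mathcal W}}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\1{{\bf 1}}
\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}
\def\dist{\operatorname{dist}}
\def\Im{\operatorname{Im}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title[Surface hopping in Anderson insulators]{A surface hopping theorem for the non-local adiabatic response of Anderson insulators}
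\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study free fermions in the Anderson model on $\Z^d$, with Fermi energy in the localized regime, under a local perturbation that varies over a long time $1/\eps$. Khemani, Nandkishore and Sondhi predicted that such a perturbation moves charge over distances of order $\log(1/\eps)$. We prove this in every dimension and find the limit law. The final state is the new ground state plus $N$ particles, where $N$ is the spectral shift. Their positions are asymptotically independent and uniform in the ball of radius $\frac12\log(1/\eps)$ of the norm that governs the decay of the Green function. Their energy is of order $(\log(1/\eps))^{-d}$. The proof follows the dynamics through infinitely many avoided crossings, with estimates that are uniform in the gaps.
\end{abstract}

\maketitle

\section{Introduction}

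Let $U_\eps$ solve the slowly driven Schr\"odinger equation
\begin{equation}\label{eq:schro}
\left\{\begin{array}{l}
i\eps\,\partial_sU_\eps(s)=H(s)U_\eps(s),\quad H(s)=H+W(s),\quad s\in[0,1],\\
U_\eps(0)={\rm Id},
\end{array}\right.
\end{equation}
on $\ell^2(\Z^d)$, $d\ge1$. Here $H=-\Delta+V$ is the Anderson Hamiltonian, with $(\Delta\psi)(x)=\sum_{y\sim x}\psi(y)$ and independent, identically distributed values $V(x)$. The real potential $W(s)$ is supported in a fixed finite set, and $W(0)=0$. The protocol lasts for a physical time $1/\eps$. We are interested in the limit $\eps\to0$ for a Fermi gas whose Fermi energy $E_F$ lies in a region of localized states.

\medskip
If $E_F$ stays in a spectral gap, the gas follows its instantaneous ground state, and the perturbation is felt only near its support. Khemani, Nandkishore and Sondhi \cite{KNS} predicted that an Anderson insulator behaves differently: a local perturbation should rearrange the charge over a distance of order $\log(1/\eps)$, so that a slower protocol disturbs a larger region. They supported this \emph{non-local adiabatic response} by a Landau--Zener heuristic and by simulations, and discussed its consequences for quantum control and for the braiding of quasiparticles. We know of no proof of the effect in any dimension.

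\subsection{Fermi projections}
The ground state of the gas at time $s$ and the true final state are described by the projections
\[
P(s)=\1_{(-\infty,E_F]}(H(s)),\qquad \Gamma_\eps=U_\eps(1)P(0)U_\eps(1)^*.
\]
The static difference $P(0)-P(1)$ was analysed, for continuum models, by Dietlein, Gebert and M\"uller \cite{DGM}. In the localized regime it is of trace class, and the spectral shift
\begin{equation}\label{def:N}
N=\tr\big(P(0)-P(1)\big)
\end{equation}
is a random integer that can be non-zero with positive probability. This is the rigorous form of the orthogonality catastrophe that was also predicted in \cite{KNS}. The dynamics conserves charge, so $\Gamma_\eps$ must hold $N$ more particles than $P(1)$. The static theory does not say where they are, what energy they have, or whether further particle-hole pairs are created.

\subsection{Adiabatic theorems}
The usual adiabatic theorem \cite{Ka,ASY,JRS} needs a spectral gap. Its gapless versions \cite{AHS,AE} need either a regular family of eigenprojections or a condition that makes resonances ineffective. In our problem resonances are the leading effect.

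The closest rigorous work is that of De Roeck, Elgart and Fraas \cite{DEF}. They show that, with high probability, a localized state follows the spectral flow of the Hamiltonian restricted to a region whose size is logarithmic in the time scale. For a one-dimensional model they also prove that eigenvectors hybridize at all scales. The first result limits the distance that a particle can travel, and the second is static. Neither shows that charge is transported. Resonances at logarithmic distances also govern the linear response to an oscillating field, see \cite{KLM}.

\subsection{Surface hopping}
A level that moves with speed $v$ and meets a second level with coupling $\gamma$ is described by the matrix
\begin{equation}\label{eq:LZ}
\begin{pmatrix}vs&\gamma\\ \gamma&0\end{pmatrix}.
\end{equation}
By the Landau--Zener formula \cite{Ha}, the state hops from one eigenvalue curve to the other with probability $\exp(-2\pi\gamma^2/(\eps|v|))$.

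Fermanian Kammerer and Lasser \cite{FL} built an effective dynamics for molecular systems on this formula. They treat the minimal gap as a free parameter, unrelated to $\eps$. They use adiabatic transport away from the crossing and, near it, a two-level normal form in which this parameter is controlled. One description then covers the three regimes
\begin{enumerate}
\item $|\gamma|\gg\sqrt\eps$: the state stays on its eigenvalue curve;
\item $|\gamma|\sim\sqrt\eps$: the state splits;
\item $|\gamma|\ll\sqrt\eps$: the state hops, as if there were no coupling.
\end{enumerate}
We borrow this idea, though not their microlocal theorem. It suits the present problem because a level that is driven by $W(s)$ meets infinitely many localized levels, with gaps of all sizes. The picture of one level sweeping through many goes back to Demkov and Osherov \cite{DO}.

\subsection{Aim and plan of the paper}
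We prove the prediction of \cite{KNS} for non-interacting fermions, in all dimensions and for all $\CC^2$ local potentials $W(s)$. Localization is assumed only near $E_F$. We obtain the final state up to a small error in trace norm, together with its limit law. The interacting systems that are also discussed in \cite{KNS} are not treated.

Section~\ref{sec:result} states the result. Section~\ref{sec:cross} describes the crossings near $E_F$ and the statistics of their gaps. Section~\ref{sec:LZ} contains the deterministic surface hopping analysis, and Section~\ref{sec:proof} combines the two. Appendix~\ref{app:ad} proves two estimates for spectral projections. Appendix~\ref{app:norm} constructs the norm that measures the gaps.

\section{A limit theorem}\label{sec:result}

We write $|x|$ for the maximum norm, $B_r=\{x\in\Z^d:|x|\le r\}$, and $\|\cdot\|_1$ for the trace norm. For $\Omega\subset\Z^d$, let $H_\Omega$ be the restriction of $H$ to $\Omega$. Its Green function is $G_\Omega(x,y;z)=\langle\delta_x,(H_\Omega-z)^{-1}\delta_y\rangle$, and $G=G_{\Z^d}$.

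\subsection{The assumptions}

\subsubsection{Disorder (A0)}
The law of $V(0)$ has a bounded density $\rho$ with compact support.

\subsubsection{Fermi energy (A1)}
There are an open interval $I\ni E_F$, an exponent $\alpha\in(0,1)$ and constants $C,c>0$ such that
\begin{equation}\label{eq:FM}
\E|G_\Omega(x,y;E+i\eta)|^\alpha\le C\e^{-c|x-y|}
\end{equation}
for all $\Omega\subset\Z^d$, $x,y\in\Omega$, $E\in I$ and $\eta\ne0$. Moreover, $E_F$ is a Lebesgue point of the density of states, and its value $n=n(E_F)$ is positive.

\subsubsection{Protocol (A2)}
The map $s\mapsto W(s)$ is deterministic and of class $\CC^2$. Its values are real potentials supported in a fixed cube $S_0$, and $W(0)=0$.

\medskip
The bound \eqref{eq:FM} holds, for example, at large disorder in any dimension and at any disorder in dimension one \cite{AM,AW}. It implies that $H_\Omega$ almost surely has pure point spectrum in $I$. It also bounds $\E\|(H_\Omega-E-i\eta)^{-1}\delta_y\|^\alpha$ uniformly in $\eta$. Hence a fixed $E\in I$ is almost surely not an eigenvalue, the vectors $(H_\Omega-E-i\eta)^{-1}\delta_y$ converge in $\ell^2$ as $\eta\to0$, and \eqref{eq:FM} extends to $\eta=0$.

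\subsection{The limit process}
The geometry of the response is given by the following norm, which is constructed in Appendix~\ref{app:norm}.

\begin{proposition}\label{prop:norm}
There is a norm $\mu$ on $\R^d$ such that
\[
\E\,\big|\log|G(0,x;E_F)|+\mu(x)\big|=o(|x|)\qquad\text{as }|x|\to\infty.
\]
\end{proposition}

We denote by $\BB=\{\mu\le1\}$ its unit ball and by $|\BB|$ the volume of this ball, and we set
\[
\ell=\tfrac12\log(1/\eps),\qquad\text{so that}\qquad \sqrt\eps=\e^{-\ell}.
\]
Let $X_1,X_2,\dots$ be uniformly distributed in $\BB$. Let $\tau_1<\tau_2<\cdots$ be the points of a Poisson process of rate one on $(0,\infty)$. The variables $X_k$, the process $(\tau_k)$ and the integer $N$ are taken to be independent.

\subsection{The result}

\begin{theorem}\label{thm:main}
Assume (A0), (A1) and (A2). Almost surely, $P(0)-P(1)$ is of trace class and $N$ is an integer. There are random orthonormal vectors $u_k$, energies $\lambda_k$ and sites $y_k$, $1\le k\le|N|$, depending on $\eps$, with the following properties as $\eps\to0$.
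\begin{enumerate}
\item For every $p>0$,
\[
\ell^p\,\Big\|\Gamma_\eps-P(1)-\sgn(N)\sum_{k=1}^{|N|}\kb{u_k}{u_k}\Big\|_1\longrightarrow0\quad\text{in probability}.
\]
\item For every $p>0$, both $\ell^p\sum_k\|(H(1)-\lambda_k)u_k\|$ and $\sum_k\sum_{|x-y_k|>2\sqrt\ell}|u_k(x)|^2$ tend to zero in probability.
\item Jointly with $N$,
\[
\Big(\frac{y_k}{\ell},\ \sgn(N)\,n|\BB|\,\ell^d(\lambda_k-E_F)\Big)_{k\le|N|}\longrightarrow(X_k,\tau_k)_{k\le|N|}\quad\text{in distribution}.
\]
\end{enumerate}
\end{theorem}

Thus there are $N$ extra particles if $N>0$ and $|N|$ holes if $N<0$, and nothing else is excited. The transported charge and the dissipated energy have explicit limits.

\begin{corollary}\label{cor:main}
For every bounded continuous function $h$ on $\R^d$, in distribution,
\begin{align}
\sum_{x\in\Z^d}h(x/\ell)\,\langle\delta_x,(\Gamma_\eps-P(0))\delta_x\rangle&\longrightarrow\sgn(N)\sum_{k=1}^{|N|}\big(h(X_k)-h(0)\big),\label{eq:charge}\\
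n|\BB|\,\ell^d\,\tr\big((H(1)-E_F)(\Gamma_\eps-P(1))\big)&\longrightarrow\sum_{k=1}^{|N|}\tau_k.\label{eq:energy}
\end{align}
Moreover, $\|\Gamma_\eps-P(1)\|_1\to|N|$ in probability.
\end{corollary}

Formula \eqref{eq:charge} is the non-local adiabatic response. It says that $|N|$ units of charge travel between the origin and uniformly distributed points of the ball $\{\mu\le\frac12\log(1/\eps)\}$. The effect occurs for arbitrarily weak perturbations:

\begin{proposition}\label{prop:pos}
If $W(1)\ne0$ and either $W(1)\ge0$ or $W(1)\le0$, then $\P(N\ne0)>0$.
\end{proposition}

\begin{remark}
The limit law depends on the protocol only through $W(1)$. If $W(1)=0$, then $N=0$, and the gas returns to its ground state with probability tending to one, although charge may have been far away at intermediate times. To describe a fixed intermediate time, one applies the theorem to the truncated protocol.
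\end{remark}

\section{Reduction to a family of avoided crossings}\label{sec:cross}

After adding a constant to $V$, we assume from now on that $E_F=0$. Let $S$ consist of $S_0$ and its nearest neighbours. On $\C^S\oplus\ell^2(S^c)$ we write
\[
H(s)=\begin{pmatrix}A(s)&T^*\\T&H'\end{pmatrix},\qquad H'=H_{S^c},
\]
and we define
\[
\chi(z)=\1_S-(H'-z)^{-1}T,\qquad m(s,z)=A(s)-z-T^*(H'-z)^{-1}T.
\]
The Schur complement formula reads
\begin{equation}\label{eq:schur}
(H(s)-z)^{-1}=(H'-z)^{-1}+\chi(z)\,m(s,z)^{-1}\chi(\bar z)^*,
\end{equation}
where $(H'-z)^{-1}$ is extended by zero on $\C^S$. Almost surely $\|H'^{-1}T\|<\infty$, so that $\chi(0)$ and $m(s):=m(s,0)$ are well defined. If $m(s)$ is invertible, then $0$ is not an eigenvalue of $H(s)$, and \eqref{eq:schur} holds at $z=0$ on the domain of $H'^{-1}$.

\subsection{The local levels}
A local level passes the Fermi energy when the real symmetric matrix $m(s)$ becomes singular. Let $\P_S$ denote the probability conditioned on the potential outside $S$.

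\begin{lemma}\label{lem:local}
Almost surely, $m(s)$ is singular only at finitely many times $0<s_1<\dots<s_M<1$. The kernel of $m(s_i)$ is spanned by one unit vector $e_i\in\R^S$, and $v_i:=e_i\cdot W'(s_i)e_i\ne0$. Moreover, almost surely,
\begin{equation}\label{eq:angle}
\lim_{\delta\to0}\ \sup_{g\in\R^S,\,\|g\|=1}\P_S\big(|e_i\cdot g|<\delta\text{ for some }i\big)=0.
\end{equation}
\end{lemma}

\begin{proof}
Fix the potential outside $S$. Then $m(s)=V|_S+W(s)+B$ with a fixed symmetric matrix $B$. We have $B_{xy}=-1$ whenever $x\sim y$ and $x\in S_0$, so the graph of $B$ is connected. If $m(s)e=0$ and $e\ne0$ has support $Z$, then
\begin{equation}\label{eq:param}
V(x)=-W(s,x)-(Be)_x/e_x\quad(x\in Z),\qquad (Be)_x=0\quad(x\in S\setminus Z).
\end{equation}
If $Z\ne S$, at least one of the linear constraints on the right is non-trivial. The corresponding potentials $V|_S$ are then parametrized in a $\CC^1$ way by $s$, by the direction of $e$ in a hyperplane of $\R^Z$, and by $V|_{S\setminus Z}$. These are $|S|-1$ parameters, so such potentials form a null set. Hence, almost surely, every null vector has full support, and so every kernel has dimension at most one.

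For $Z=S$, formula \eqref{eq:param} defines a $\CC^1$ map $(s,[e])\mapsto V|_S$ between manifolds of dimension $|S|$. Differentiating $m(s)e=0$ and multiplying by $e$ gives
\[
\sum_xe_x^2\,\d V(x)=-\big(e\cdot W'(s)e\big)\,\d s.
\]
Points with $e\cdot W'(s)e=0$ are therefore critical, and their image is null by Sard's theorem. The images of the hypersurfaces $\{s=0\}$, $\{s=1\}$ and $\{e\cdot g=0\}$, for a fixed $g\neq0$, are null as well. Since $v_i$ is the derivative of the vanishing eigenvalue, the singular times are isolated and hence finite in number.

Finally, let $\delta_k\to0$ and let the unit vectors $g_k$ converge to $g$. If $\min_i|e_i\cdot g_k|<\delta_k$ for infinitely many $k$, then $e_i\cdot g=0$ for some $i$, which is a null event. Fatou's lemma and the compactness of the sphere give \eqref{eq:angle}.
\end{proof}

Let $n_-$ denote the number of negative eigenvalues. We set
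\begin{equation}\label{def:flow}
N_*=\sum_{i=1}^M\sgn(v_i)=n_-(m(0))-n_-(m(1)).
\end{equation}
We shall see in Section~\ref{sec:proof} that $N_*=N$.

\subsection{The distant levels and their gaps}
We call \emph{modes} the eigenpairs $(E_j,\phi_j)$ of $H'$ with $E_j\in I$, where the $\phi_j$ are real and orthonormal. Let $x_j$ be a site where $|\phi_j|$ is maximal, and let
\[
g_j=T^*\phi_j\in\R^S.
\]
The number $\|g_j\|$ is the gap parameter of the mode. All these objects depend only on the potential outside $S$.

For $y\notin S$, let $H''=H_{S^c\setminus\{y\}}$ and
\[
\psi_y(E)=\delta_y+\lim_{\eta\to0}(H''-E-i\eta)^{-1}\sum_{u\sim y,\,u\notin S}\delta_u,
\]
whenever the limit exists in $\ell^2$. This vector does not depend on $V(y)$. For fixed $E\in I$ it almost surely equals $G_{S^c}(\cdot,y;E)/G_{S^c}(y,y;E)$, and by \eqref{eq:FM},
\begin{equation}\label{eq:psi}
\E|\psi_y(E)(x)|^\alpha\le C\e^{-c|x-y|}.
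\end{equation}

We use spectral averaging \cite{SW}: the mean over $V(y)$ of the spectral measure of $\delta_y$ is at most $\|\rho\|_\infty$ times Lebesgue measure. In particular, almost surely and for all $y$, the spectral measure of $\delta_y$ for $H'$ does not charge the eigenvalues of $H''$. An eigenvector of $H'$ that vanishes at $y$ is an eigenvector of $H''$. Hence, as in \cite{Si}, the $E_j$ are simple, and $\phi_j=\phi_j(y)\psi_y(E_j)$ whenever $\phi_j(y)\ne0$. A second use of spectral averaging gives
\begin{equation}\label{eq:aver}
\E\sum_{E_j\in J}\phi_j(y)^2\,\Phi\big(\phi_j/\phi_j(y)\big)\le\|\rho\|_\infty\int_J\E\,\Phi(\psi_y(E))\,\d E
\end{equation}
for every interval $J\subset I$ and every Borel function $\Phi\ge0$ on $\ell^2(S^c)$.

We also need the following extension of Minami's theorem \cite{Mi}.

\begin{theorem}[Killip and Nakano \cite{KN}]\label{thm:KN}
Under (A0) and (A1), with $E_F=0$, the random measures on $\R\times\R^d$ given by
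\[
\xi_\ell(f)=\sum_{x\in\Z^d}\big\langle\delta_x,f(\ell^dH,x/\ell)\,\delta_x\big\rangle,\qquad f\in\CC_c(\R\times\R^d),
\]
converge in distribution, as $\ell\to\infty$, to the Poisson process of intensity $n\,\d E\,\d x$.
\end{theorem}

The next proposition adds the gap parameters to this picture.

\begin{proposition}\label{prop:modes}
Fix $K\ge1$ and let $J=[-K\ell^{-d},K\ell^{-d}]$. There is a finite random set $\JJ$ of modes with energies in $J$ such that, as $\ell\to\infty$, the following holds.
\begin{enumerate}
\item The points $(\ell^dE_j,x_j/\ell)$, $j\in\JJ$, converge in distribution to the Poisson process of intensity $n$ on $[-K,K]\times5\BB$. They are asymptotically independent of every fixed function of $V$.
\item In probability,
\[
\max_{j\in\JJ}\big|\ell^{-1}\log\|g_j\|+\mu(x_j/\ell)\big|\to0,\qquad\max_{j\in\JJ}\sum_{|x-x_j|>2\sqrt\ell}\phi_j(x)^2\to0.
\]
\item With probability tending to one, $\sum_{E_j\in J,\,j\notin\JJ}\|g_j\|^2\le\e^{-8\ell}=\eps^4$.
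\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Removing finitely many sites.} For a finite set $S'$, define $\xi_\ell^{S'}$ like $\xi_\ell$, with $H$ replaced by its restriction to $\Z^d\setminus S'$. We claim that $\xi_\ell(f)-\xi^{S'}_\ell(f)\to0$ in probability for all $f\in\CC_c$.

First take $f(E,x)=h(x)\Im(E-\zeta)^{-1}$ with $h\in\CC_c(\R^d)$ and $\Im\zeta>0$. By \eqref{eq:schur} for the set $S'$, the difference is at most $C\ell^{-d}\|\chi(z)\|^2\|m(0,z)^{-1}\|$, where $z=\zeta\ell^{-d}$. Since $|t|\le C_\zeta|t-z|$ for real $t$, the operator $\chi(z)$ stays bounded. For the same reason $m(0,z)$ tends to $m(0,0)$, which is almost surely invertible. So the difference tends to zero. Poisson kernels span a dense subspace of $L^1(\R)$. By spectral averaging, both measures give $|f_1(E)h(x)|$ an expectation of at most $C_h\|f_1\|_{L^1}$. The claim follows for products $f_1h$, and then for all $f\in\CC_c$.

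Thus $\xi^S_\ell$ has the limit of Theorem~\ref{thm:KN}. Since $\xi^{S'}_\ell$ is independent of $V|_{S'}$, the measure $\xi_\ell^S$ is asymptotically independent of every event that depends on finitely many sites. By approximation, the same holds for every fixed event.

\emph{Far modes.} Let $R$ be large, with $6\BB\subset\{|x|<R/2\}$. Call a mode with $E_j\in2J$ \emph{near} if $\|\1_{B_{R\ell}}\phi_j\|^2\ge1/2$, and \emph{far} otherwise. By \eqref{eq:psi} and \eqref{eq:aver},
\[
\E\sum_{j\text{ far}}\|\1_{B_{R\ell/2}}\phi_j\|^2\le2\|\rho\|_\infty\sum_{|y|>R\ell}\int_{2J}\E\min\big(1,\|\1_{B_{R\ell/2}}\psi_y(E)\|^2\big)\,\d E\le C\e^{-10\ell},
\]
provided that $R$ is large enough. With probability tending to one, the far modes therefore have total mass at most $\e^{-9\ell}$ in $B_{R\ell/2}$. In particular, they satisfy $\sum\|g_j\|^2\le C\e^{-9\ell}$.

\emph{Near modes.} By \eqref{eq:aver}, their expected number is at most $2\|\rho\|_\infty|2J|\,|B_{R\ell}|$, which is bounded. Call $\psi\in\ell^2(S^c)$ \emph{good at $y$} if
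\[
\|\psi\|\le\ell,\qquad\sum_{|x-y|>\sqrt\ell}|\psi(x)|^2\le\ell^{-4},\qquad\big|\log\|T^*\psi\|+\mu(y)\big|\le t_\ell\,\ell.
\]
If $t_\ell\to0$ slowly enough, then $\psi_y(E)$ is good at $y$ with probability $1-o(1)$, uniformly in $y\in B_{R\ell}\setminus S$ and $E\in2J$. For the first two conditions this follows from \eqref{eq:psi}. For the third, \eqref{eq:schur} gives
\[
\big(G(x,y;E)\big)_{x\in S}=-G_{S^c}(y,y;E)\,m(0,E)^{-1}\,T^*\psi_y(E).
\]
The quantities $\|m(0,E)^{\pm1}\|$ and $|G_{S^c}(y,y;E)|^{\pm1}$ have bounded moments of order $\alpha$, because their entries are sums of bounded terms and of Green functions. So the third condition follows from Lemma~\ref{lem:uniform}.

By \eqref{eq:aver}, the expected number of near modes for which no $\phi_j/\phi_j(y)$ with $y\in B_{R\ell}$ is good at $y$ is at most
\[
2\|\rho\|_\infty\sum_{y\in B_{R\ell}\setminus S}\int_{2J}\P\big(\psi_y(E)\text{ is not good at }y\big)\,\d E=o(1).
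\]
If $\phi_j/\phi_j(y)$ is good at $y$, then $\ell^{-1}\le|\phi_j(y)|\le1$ and $|x_j-y|\le\sqrt\ell$. This proves (2), with the maxima taken over all near modes.

For continuous $f$ with compact support in $(-2K,2K)\times\{|x|<R/2\}$, we conclude that
\[
\xi^S_\ell(f)-\sum_{j\text{ near}}f(\ell^dE_j,x_j/\ell)\longrightarrow0\quad\text{in probability}.
\]
Let $\JJ$ be the set of near modes with $E_j\in J$ and $\mu(x_j)\le5\ell$. The boundary of $[-K,K]\times5\BB$ has measure zero, so (1) follows. With probability tending to one, each of the other near modes in $J$ has $\|g_j\|^2\le\e^{-9\ell}$, and their number is tight. This gives (3).
\end{proof}

\section{Reduction to Landau--Zener models}\label{sec:LZ}

This section is deterministic. We fix a potential for which the almost sure statements of Section~\ref{sec:cross} hold, and numbers $K\ge1$ and $\delta,\kappa\in(0,1/10)$. The constants $C,c$ may depend on all these data, but not on $\eps$.

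\subsection{The hopping rule}
We say that $\eps$ is \emph{regular} if the modes with energies in $J=[-K\ell^{-d},K\ell^{-d}]$ split into a strong class $\SS$, a weak class $\WW$ and a negligible class $\NN$ with the following properties.
\begin{itemize}
\item[(R1)] The set $\SS\cup\WW$ has at most $1/\delta$ elements. Their energies are at distance at least $\delta\ell^{-d}$ from each other, from $0$ and from the ends of $J$. There are at least $M+1$ strong energies on each side of $0$.
\item[(R2)] For $j\in\SS$ we have $\eps^{1/2-\kappa}\le\|g_j\|\le\eps^\kappa$. For $j\in\WW$ we have $\|g_j\|\le\eps^{1/2+\kappa}$. Moreover, $\sum_{j\in\NN}\|g_j\|^2\le\eps^4$.
\item[(R3)] For $j\in\SS$ and $1\le i\le M$ we have $|e_i\cdot g_j|\ge\delta\|g_j\|$.
\end{itemize}
We label the strong modes so that $\dots<E_{-1}<E_0<0<E_1<E_2<\cdots$. For $|k|\le M$ we set
\[
\Delta_k=\sum_{j=1}^k\kb{\phi_j}{\phi_j}\quad(k\ge0),\qquad\Delta_k=-\sum_{j=k+1}^0\kb{\phi_j}{\phi_j}\quad(k<0).
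\]
We also put $b_0=0$, and $b_k=(E_k+E_{k+1})/2$ for $0<|k|\le M$.

\begin{proposition}\label{prop:hop}
For all sufficiently small regular $\eps$,
\[
\|\Gamma_\eps-P(1)-\Delta_{N_*}\|_1\le C\eps^{\kappa/2}.
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{The reduced operators}
For $\AA\subset\SS$ let $Q_\AA=\1_{\R\setminus J}(H')+\sum_{j\in\AA}\kb{\phi_j}{\phi_j}$, and let $H_\AA(s)$ be the compression of $H(s)$ to $\C^S\oplus{\rm Ran}\,Q_\AA$. We call $E\in J$ \emph{admissible} for $\AA$ if its distance to the ends of $J$ and to the energies $E_j$, $j\in\AA$, is at least $\delta\ell^{-d}/2$. For such $E$ we define
\[
\chi_\AA(E)=\1_S-(H'-E)^{-1}Q_\AA T,\qquad m_\AA(s,E)=A(s)-E-T^*(H'-E)^{-1}Q_\AA T.
\]
On the spectrum of $H'$ in ${\rm Ran}\,Q_\AA$ we have $|t|\le C|t-E|$. On $J$ we have $|t|^{-1}\le K\ell^{-d}t^{-2}$. Since $\|H'^{-1}T\|<\infty$, it follows that
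\begin{equation}\label{eq:mA}
1\le-\partial_Em_\AA=\chi_\AA^*\chi_\AA\le C_1,\qquad\|m_\AA(s,E)-m(s)\|\le C\ell^{-d}.
\end{equation}
The difference $m_\AA(s,E)-m(s)$ does not depend on $s$.

We now apply matrix perturbation theory and Lemma~\ref{lem:local}. In a fixed small neighbourhood of $s_i$, the matrix $m_\AA(s,E)$ has a simple eigenvalue $\beta(s,E)$ with unit eigenvector $e(s,E)$, while its other eigenvalues have modulus at least $c$. They satisfy
\begin{equation}\label{eq:beta}
\begin{gathered}
\sgn(v_i)\,\partial_s\beta\ge c,\qquad1\le-\partial_E\beta\le C_1,\\
|\beta|+\|e-e_i\|\le C(|s-s_i|+\ell^{-d}).
\end{gathered}
\end{equation}
Thus $\beta(\cdot,E)$ has exactly one zero $s_i(E)=s_i+O(\ell^{-d})$. Outside these neighbourhoods, $m_\AA^{-1}$ is bounded. Put $\varrho(s,E)=\min_i|s-s_i(E)|$, with $\varrho=1$ if $M=0$. Then $\|m_\AA(s,E)^{-1}\|\le C/\varrho(s,E)$ on $[0,1]$, and the Schur complement formula gives
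\begin{equation}\label{eq:res}
\|(H_\AA(s)-E)^{-1}\1_S\|\le\frac C{\varrho(s,E)},\qquad\|(H_\AA(s)-E)^{-1}\|\le C\ell^d+\frac C{\varrho(s,E)}.
\end{equation}

\subsection{The crossings with small gap}
The coupling of the mode $j$ to $S$ is the operator $\CC_j=\kb{\phi_j}{g_j}+\kb{g_j}{\phi_j}$. Set
\[
\CC=\sum_{j\in\WW\cup\NN}\CC_j,\qquad\widetilde H(s)=H(s)-\CC=H_\SS(s)\oplus\sum_{j\in\WW\cup\NN}E_j\kb{\phi_j}{\phi_j},
\]
and let $\widetilde U_\eps(s)$ be the propagator of $\widetilde H$.

\begin{lemma}\label{lem:weak}
We have $\|U_\eps(1)-\widetilde U_\eps(1)\|_1\le C\eps^\kappa$.
\end{lemma}

\begin{proof}
Away from the crossings we remove the weak couplings by first order perturbation theory. For $j\in\WW$, the energy $E_j$ is admissible for $\SS$. Choose a $\CC^1$ cut-off $0\le\theta_j\le1$ that vanishes where $\varrho(s,E_j)\le\sqrt\eps$, equals one where $\varrho(s,E_j)\ge2\sqrt\eps$, and satisfies $|\theta_j'|\le C\eps^{-1/2}$. Define
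\[
f_j(s)=\theta_j(s)(H_\SS(s)-E_j)^{-1}g_j,\qquad Z(s)=\sum_{j\in\WW}\big(\kb{f_j(s)}{\phi_j}-\kb{\phi_j}{f_j(s)}\big).
\]
Then $[\widetilde H,Z]=\sum_{j\in\WW}\theta_j\CC_j$, and therefore
\[
\partial_s\big(\widetilde U_\eps^*(1+Z)U_\eps\big)=\widetilde U_\eps^*\Big(Z'-\frac i\eps\Big[\sum_{j\in\WW}(1-\theta_j)\CC_j+\sum_{j\in\NN}\CC_j+Z\CC\Big]\Big)U_\eps.
\]
Since $W'$ is supported in $S$, the first bound in \eqref{eq:res} gives $\|f_j\|\le C\|g_j\|/\varrho$ and $\|f_j'\|\le C\|g_j\|/\varrho^2$, where $\varrho\ge\sqrt\eps$ on the support of $f_j$. By (R2),
\[
\int_0^1\|Z'\|_1\,\d s\le C\eps^\kappa,\qquad\frac1\eps\int_0^1\|Z\CC\|_1\,\d s\le C\ell\,\eps^{2\kappa},\qquad\|Z(0)\|_1+\|Z(1)\|_1\le C\eps^{1/2}.
\]
Each $1-\theta_j$ is supported in a set of measure $O(\sqrt\eps)$, so these terms contribute $O(\eps^\kappa)$. Finally, $\sum_{j\in\NN}\CC_j$ has rank at most $2|S|$ and norm at most $2\eps^2$, so it contributes $O(\eps)$. Integration over $[0,1]$ proves the lemma.
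\end{proof}

\subsection{The normal form for the crossings with large gap}
Let $I_i=[s_i-\ell^{-d/2},s_i+\ell^{-d/2}]$. For small $\eps$ these intervals are disjoint and contained in $(0,1)$. Outside their interiors, \eqref{eq:res} shows that each $b_k$ is at distance at least $c\ell^{-d}$ from the spectrum of $H_\SS(s)$. There we set
\[
\Pi_k(s)=\1_{(-\infty,b_k)}(H_\SS(s)),\qquad|k|\le M.
\]

\begin{lemma}\label{lem:gap}
Let $1\le i\le M$ and $-M<k\le M$. There is a time $s_*$ such that, for every $s\in I_i$, the energy $E_k$ lies in a gap of the spectrum of $H_\SS(s)$ of length at least
\begin{equation}\label{eq:gap}
c\min\big(\ell^{-d},\ |s-s_*|+\|g_k\|\big).
\end{equation}
If $v_i>0$, the projection $\1_{(-\infty,E_k)}(H_\SS(s))$ equals $\Pi_{k-1}(s)$ at the left end of $I_i$ and $\Pi_k(s)$ at the right end. If $v_i<0$, the two ends are interchanged.
\end{lemma}

\begin{proof}
Every $E\in[b_{k-1},b_k]$ is admissible for $\AA=\SS\setminus\{k\}$. Such an energy belongs to the spectrum of $H_\SS(s)$ if and only if the matrix
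\[
\begin{pmatrix}m_\AA(s,E)&g_k\\g_k^{T}&E_k-E\end{pmatrix}
\]
is singular. On the orthogonal complement of $e(s,E)$ in $\R^S$, the matrix $m_\AA$ has a bounded inverse. Eliminating this block leaves the Landau--Zener normal form
\[
\begin{pmatrix}\beta(s,E)&\gamma\\ \gamma&E_k-E-r\end{pmatrix},\qquad\gamma=e(s,E)\cdot g_k,\qquad|r|\le C\|g_k\|^2,
\]
in which the remainder is controlled by the gap parameter itself. By (R3) and \eqref{eq:beta}, we have $|\gamma|\ge\delta\|g_k\|/2$ and $|\beta|\le C\ell^{-d/2}$ on $I_i$. Hence $|\beta r|\le\gamma^2/2$ for small $\eps$.

Put $x=E-E_k$ and $\beta_0=\beta(s,E_k)$. By \eqref{eq:beta}, $\beta(s,E)=\beta_0-ax$ with some $a\in[1,C_1]$. So $E$ can belong to the spectrum only if
\begin{equation}\label{eq:cond}
x(ax-\beta_0)\ge\gamma^2/2\ge\delta^2\|g_k\|^2/8.
\end{equation}
This fails for all $x$ between $0$ and $\beta_0/C_1$. If $|\beta_0|\le\delta\|g_k\|$, it also fails for $|x|\le c\|g_k\|$ with $c$ small. Since $|\beta_0|\ge c|s-s_*|$ with $s_*=s_i(E_k)$, we obtain \eqref{eq:gap}.

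At the ends of $I_i$ we have $|\beta_0|\ge c\ell^{-d/2}$, which is much larger than $|J|$. The gap that contains $E_k$ then contains $b_k$ if $\beta_0>0$, and $b_{k-1}$ if $\beta_0<0$. The sign of $\beta_0$ is that of $v_i(s-s_*)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hop}}
We transport $\Pi_0(0)$ with the propagator of $H_\SS$, using Lemma~\ref{lem:adiab}. Between the intervals $I_i$, each $\Pi_k(s)$ is transported with an error $O(\eps\ell^{3d})$ in trace norm. On $I_i$, Lemma~\ref{lem:gap} shows that $\1_{(-\infty,E_k)}(H_\SS(s))$ is transported with an error of at most
\[
C\eps\big(\ell^{3d}+\|g_k\|^{-2}\big)\le C\eps^{2\kappa}.
\]
So the passage through $I_i$ changes the index of $\Pi_k$ by $\sgn(v_i)$. The index never leaves $[-M,M]$, and its final value is $N_*$. Let $Q$ be the projection onto the modes in $\WW\cup\NN$ with negative energy. It commutes with $\widetilde U_\eps$, and hence
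\begin{equation}\label{eq:transport}
\big\|\widetilde U_\eps(1)\big(\Pi_0(0)+Q\big)\widetilde U_\eps(1)^*-\Pi_{N_*}(1)-Q\big\|_1\le C\eps^{2\kappa}.
\end{equation}

It remains to identify these projections at $s\in\{0,1\}$. Let
\[
H^0(s)=H_\emptyset(s)\oplus H'\1_J(H'),\qquad P^0(s)=\1_{(-\infty,0)}(H^0(s)).
\]
Then
\[
H(s)-H^0(s)=\sum_{x\in S}\big(\kb{\delta_x}{w_x}+\kb{w_x}{\delta_x}\big),\qquad w_x=\1_J(H')T\delta_x,
\]
with $\|w_x\|\le C\eps^\kappa$ and $\|H'^{-1}w_x\|\le C$. By \eqref{eq:schur} and \eqref{eq:res}, both $H(s)^{-1}$ and $H^0(s)^{-1}$ map $\delta_x$ and $w_x$ to vectors of norm at most $C$. Lemma~\ref{lem:static} gives
\[
\|P(s)-P^0(s)\|_1\le C\eps^{\kappa/2}.
\]

Next compare $H_\SS(s)$ with $H_\emptyset(s)\oplus\sum_{j\in\SS}E_j\kb{\phi_j}{\phi_j}$. They differ by $\sum_{j\in\SS}\CC_j$, and both resolvents at $b_k$ have norm at most $C\ell^d$. By \eqref{eq:res}, $H_\emptyset(s)$ has no spectrum between $0$ and $b_k$. A second application of Lemma~\ref{lem:static} therefore gives
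\[
\|\Pi_k(s)+Q-P^0(s)-\Delta_k\|_1\le C\ell^d\eps^\kappa.
\]
We insert the last two estimates into \eqref{eq:transport}, and we replace $\widetilde U_\eps$ by $U_\eps$ with Lemma~\ref{lem:weak}.\qed

\section{The proof of the main result}\label{sec:proof}

\subsection{Regularity is typical}
Let $\vartheta>0$. We show that $K,\delta,\kappa$ can be chosen so that
\begin{equation}\label{eq:typical}
\liminf_{\eps\to0}\P(\eps\text{ is regular})\ge1-3\vartheta.
\end{equation}
Consider the limiting Poisson process of Proposition~\ref{prop:modes}, independent of $M$. Since $n>0$ and $M<\infty$, we can choose $K$ so that, with probability at least $1-\vartheta$, it has at least $M+1$ points in each of $(0,K)\times\BB$ and $(-K,0)\times\BB$. Then we choose $\delta$ and $\kappa$ so small that, outside a further event of probability $\vartheta$:
\begin{itemize}
\item it has fewer than $k_0:=1/\delta$ points;
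\item their energies are at distance more than $\delta$ from each other and from $0$ and $\pm K$;
\item no point $(E,x)$ has $\mu(x)\le3\kappa$ or $|\mu(x)-1|\le3\kappa$.
\end{itemize}
The last condition excludes the splitting regime of \eqref{eq:LZ}. All these conditions are stable under small displacements of the points.

Let $\SS$ be the set of modes in $J$ with $\|g_j\|\ge\sqrt\eps$. Let $\WW=\JJ\setminus\SS$, and let $\NN$ consist of the other modes in $J$. By Proposition~\ref{prop:modes}, (R1) and (R2) hold with probability at least $1-2\vartheta-o(1)$.

The set $\SS$ and the vectors $g_j$ depend only on the potential outside $S$. So the probability that $|\SS|\le k_0$ and that (R3) fails with a constant $\delta'$ is at most $k_0$ times the expectation of the supremum in \eqref{eq:angle}, taken at $\delta'$. This is less than $\vartheta$ for small $\delta'\le\delta$. Replacing $\delta$ by $\delta'$ only weakens (R1), and \eqref{eq:typical} follows.

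\subsection{Proof of Theorem~\ref{thm:main}}
Among the modes with $\|g_j\|\ge\sqrt\eps$, take the first $N_*$ above $0$ if $N_*>0$, and the first $|N_*|$ below $0$ if $N_*<0$, in order of increasing $|E_j|$. Let $(u_k,\lambda_k,y_k)$ be the corresponding triples $(\phi_j,E_j,x_j)$. If there are too few such modes, which has vanishing probability by \eqref{eq:typical}, we make an arbitrary choice. This definition does not involve $K$, $\delta$ or $\kappa$.

The constant in Proposition~\ref{prop:hop} is almost surely finite, and the threshold for $\eps$ is almost surely positive. Since $\vartheta$ is arbitrary and $\ell^p\eps^{\kappa/2}\to0$, statement (1) holds with $N_*$ in place of $N$. We have $\|(H(1)-E_j)\phi_j\|=\|g_j\|$, which is at most $\eps^\kappa$ for a strong mode. Together with Proposition~\ref{prop:modes}(2), this gives (2).

By Proposition~\ref{prop:modes}, for every $K$, the points $(\ell^dE_j,x_j/\ell)$ of the modes in $J$ with $\|g_j\|\ge\sqrt\eps$ converge to a Poisson process of intensity $n$ on $[-K,K]\times\BB$, independent of $N_*$. The energies of this process have rate $n|\BB|$, and its positions are independent and uniform in $\BB$. This proves (3).

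It remains to identify $N_*$. By Lemma~\ref{lem:static} and \eqref{eq:schur}, the operator $P(0)-P(1)$ is almost surely of trace class. By Duhamel's formula, $U_\eps(1)=\e^{-iH/\eps}(1+Y)$ with $Y$ of trace class. Since $1+Y$ is unitary,
\[
\tr(\Gamma_\eps-P(0))=\tr\big(P(0)(Y+Y^*+Y^*Y)\big)=0.
\]
Hence $N=\tr(\Gamma_\eps-P(1))$ for every $\eps$. By (1), the right side tends to $N_*$ in probability, so $N=N_*$ almost surely.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
Write $\Gamma_\eps-P(0)=(\Gamma_\eps-P(1))+(P(1)-P(0))$. The second term is a fixed operator of trace class, so its contribution to \eqref{eq:charge} tends to $-Nh(0)$. By Theorem~\ref{thm:main}, the first contributes $\sgn(N)\sum_kh(y_k/\ell)+o(1)$ in probability. Since $H(1)$ is bounded, the trace in \eqref{eq:energy} equals $\sgn(N)\sum_k(\lambda_k-E_F)+o(\ell^{-d})$ in probability. Both limits now follow from statement (3). The last assertion follows from statement (1).\qed

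\subsection{Proof of Proposition~\ref{prop:pos}}
We treat $W(1)\ge0$, the other case being symmetric. After a translation, $W(1)\ge\lambda\kb{\delta_0}{\delta_0}$ for some $\lambda>0$. Write $G(0,0;z)=(V(0)-a(z))^{-1}$, where $a(z)$ is independent of $V(0)$, and put $a=a(0)$. We have
\[
\det\big(m(0)+\lambda\kb{\delta_0}{\delta_0}\big)=\big(1+\lambda G(0,0;0)\big)\det m(0).
\]
By \eqref{def:flow} and monotonicity, $N\ge1$ whenever $a-\lambda<V(0)<a$.

The law of $a$ has no atoms. Indeed, as a function of $V(u)$ for a fixed neighbour $u$ of $0$, it has the form $c_1+c_2^2/(V(u)-c_3)$. Here $c_2/(V(u)-c_3)=G(u,0;0)/G(0,0;0)$, which is almost surely non-zero by Lemma~\ref{lem:metric}.

Suppose that $\P(a-\lambda<V(0)<a)=0$. Then, almost surely, $(a-\lambda,a)$ does not meet the support of $\rho$. The complement of this support has countably many components, and $a$ almost surely avoids their end points. So $a\notin{\rm supp}\,\rho$ almost surely. The integrals $\int\Im(v-a(i\eta))^{-1}\rho(v)\,\d v$ therefore tend to zero as $\eta\downarrow0$, and they are bounded by $\pi\|\rho\|_\infty$. Hence $\pi n=\lim_{\eta\downarrow0}\E\Im G(0,0;i\eta)=0$, which contradicts (A1).\qed

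\appendix

\section{Proof of adiabatic transport}\label{app:ad}

The first lemma is the standard adiabatic estimate \cite{Ka,ASY,JRS}. We include its proof because we need the trace norm and the dependence on the gap.

\begin{lemma}\label{lem:adiab}
Let $L(s)=L_0+W(s)$, $s\in[t_1,t_2]$, with $L_0$ bounded and self-adjoint, and let $U$ solve $i\eps\partial_sU=LU$, $U(t_1)={\rm Id}$. Suppose that a fixed energy $E$ lies, for every $s$, in a gap of the spectrum of $L(s)$ of length at least $\omega(s)$, where $\omega$ is continuous with values in $(0,1]$. Then $\Pi(s)=\1_{(-\infty,E)}(L(s))$ satisfies
\[
\|U(t_2)\Pi(t_1)U(t_2)^*-\Pi(t_2)\|_1\le C\eps\Big(\sup\omega^{-2}+\int_{t_1}^{t_2}\omega^{-3}\,\d s\Big),
\]
where $C$ depends only on $\sup(\|W'\|_1+\|W''\|_1)$.
\end{lemma}

\begin{proof}
Let $R=(L(s)-E-i\eta)^{-1}$. Then
\[
\Pi'=\frac1{2\pi}\int_\R RW'R\,\d\eta,\qquad\text{and we set}\qquad Y=\frac1{4\pi}\int_\R\big(R^2W'R-RW'R^2\big)\,\d\eta.
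\]
Since $\int R^2\,\d\eta=0$, we have $[L,Y]=\Pi'$. Therefore $\partial_s\big(U^*(\Pi+i\eps Y)U\big)=i\eps\,U^*Y'U$. By Cauchy's theorem we may, locally in $s$, replace $E$ in the definition of $Y$ by a point of the same gap at distance at least $\omega(s)/3$ from the spectrum. This gives $\|Y\|_1\le C\omega^{-2}$ and $\|Y'\|_1\le C\omega^{-3}$.
\end{proof}

The second lemma needs no gap.

\begin{lemma}\label{lem:static}
Let $L_1,L_2$ be bounded and self-adjoint with $L_1-L_2=\sum_r\kb{f_r}{h_r}$, a finite sum. Suppose that $E$ is an eigenvalue of neither, and put $P_i=\1_{(-\infty,E)}(L_i)$. Then
\[
\|P_1-P_2\|_1\le\sum_r\Big(\|f_r\|\,\|(L_1-E)^{-1}f_r\|\,\|h_r\|\,\|(L_2-E)^{-1}h_r\|\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $E=0$. The operator $\e^{-t|L_1|}P_1(1-P_2)\e^{-t|L_2|}$ tends strongly to zero as $t\to\infty$. Integrating its derivative, we find
\[
P_1(1-P_2)=-\int_0^\infty\e^{-t|L_1|}P_1(L_1-L_2)(1-P_2)\e^{-t|L_2|}\,\d t.
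\]
Now apply the Cauchy--Schwarz inequality and
\[
\int_0^\infty\|\e^{-t|L|}f\|^2\,\d t=\tfrac12\langle f,|L|^{-1}f\rangle\le\tfrac12\|f\|\,\|L^{-1}f\|.
\]
The same bound holds for $(1-P_1)P_2$, and $P_1-P_2=P_1(1-P_2)-(1-P_1)P_2$.
\end{proof}

\section{The decay norm of the Green function}\label{app:norm}

Below the spectrum the Green function is positive, and its decay norm was obtained from subadditivity by Zerner \cite{Ze}. The argument follows the shape theorem of first-passage percolation \cite{ADH}. Inside the spectrum there are cancellations. We control them by averaging over one site and then follow the same pattern. Recall that $E_F=0$. We write $G(x,y)=G(x,y;0)$ and $D(x,y)=-\log|G(x,y)|$.

\begin{lemma}\label{lem:metric}
For all $x,y,z\in\Z^d$ we have $\E|D(x,y)|\le C(1+|x-y|)$ and
\begin{equation}\label{eq:triangle}
D(x,z)\le D(x,y)+D(y,z)+Y_{xyz},\qquad Y_{xyz}\ge0,\qquad\E Y_{xyz}\le C_0.
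\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=1/G(y,y)$. This is $V(y)$ minus a quantity independent of $V(y)$. The Schur complement formula at $y$ gives
\[
G(x,y)=\frac{\psi(x)}\sigma,\qquad G(x,z)=G_{\Z^d\setminus\{y\}}(x,z)+\frac{\psi(x)\psi(z)}\sigma,
\]
where $\psi$ is independent of $V(y)$ and the depleted Green function is extended by zero. If $\psi(x)\psi(z)\ne0$, then
\[
\frac{G(x,z)}{G(x,y)G(y,z)}=\sigma(1+q\sigma)
\]
with a real $q$ independent of $V(y)$. If $|\sigma(1+q\sigma)|<t$, then either $|\sigma|<2t$, or $|1+q\sigma|<1/2$ and $|1+q\sigma|<2t|q|$. These values of $\sigma$ have measure at most $8t$, and hence conditional probability at most $8\|\rho\|_\infty t$. This proves \eqref{eq:triangle}.

By \eqref{eq:FM}, the negative part of $D(x,y)$ has bounded expectation. By \eqref{eq:triangle}, it remains to bound $\E D(x,y)$ from above for $x\sim y$. Let $\Lambda=x+B_1$. The matrix $(G(u,v))_{u,v\in\Lambda}$ is the inverse of a Schur complement $m_\Lambda$, whose entries have bounded moments of order $\alpha$. The matrix $m_\Lambda-V|_\Lambda$ is independent of $V|_\Lambda$. Moreover $m_\Lambda(y,x)=-1$, because $x$ has no neighbour outside $\Lambda$.

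By Cramer's rule, $|G(x,y)|=|F|/|\det m_\Lambda|$. The minor $F$ is affine in each $V(u)$, $u\in\Lambda\setminus\{x,y\}$, and the product of these variables has coefficient $\pm1$. Since $\rho$ is bounded, $\E\log|a+bV(u)|\ge\log|b|-C$ for all constants $a,b$. Integrating one variable at a time gives $\E\log|F|\ge-C$. As $\E\log^+|\det m_\Lambda|\le C$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
The function $h(x)=\E D(0,x)+C_0$ is even and subadditive. By \eqref{eq:FM}, Jensen's inequality and Lemma~\ref{lem:metric}, we have $c|x|-C\le h(x)\le C(1+|x|)$. Hence
\[
\mu(x)=\lim_{k\to\infty}h(kx)/k=\inf_{k\ge1}h(kx)/k
\]
extends to a norm on $\R^d$, and $\E D(0,x)\ge\mu(x)-C_0$. It therefore suffices to show that $\E(D(0,x)-\mu(x))^+=o(|x|)$.

Let $z\ne0$. We iterate \eqref{eq:triangle} along $0,z,2z,\dots$ and apply the $L^1$ ergodic theorem to the sequence $D(jz,(j+1)z)$. This gives
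\[
\limsup_{k\to\infty}k^{-1}\E\big(D(0,kz)-k\mu(z)\big)^+\le h(z)-\mu(z)+C_0.
\]
Given $t>0$, choose finitely many $z$ whose directions are $t$-dense. After multiplying them by a large integer, the right side is at most $t|z|$ for each of them. Every large $x$ can be written as $kz+x'$ with one of these $z$ and $|x'|\le Ct|x|$. Lemma~\ref{lem:metric} then yields $\E(D(0,x)-\mu(x))^+\le Ct|x|$.
\end{proof}

Finally, the same norm describes the whole energy window that we need.

\begin{lemma}\label{lem:uniform}
For all $K,R,t>0$,
\[
\P\Big(\big|\log|G(x,y;E)|+\mu(x-y)\big|>t\ell\Big)\longrightarrow0\qquad\text{as }\ell\to\infty,
\]
uniformly in $x,y\in B_{R\ell}$ and $|E|\le K\ell^{-d}$.
\end{lemma}

\begin{proof}
We may assume $t\le1$. For $E=0$, the claim follows from Proposition~\ref{prop:norm} and Lemma~\ref{lem:metric}. Let $\Lambda=B_{R'\ell}$. The resolvent identity, the Cauchy--Schwarz inequality and \eqref{eq:FM} give
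\[
\E|G(x,y;E)-G_\Lambda(x,y;E)|^{\alpha/2}\le C\e^{-c\dist(x,\Lambda^c)}.
\]
If $R'$ is large, this difference is at most $\e^{-\mu(x-y)-2\ell}$ with probability tending to one. It therefore suffices to compare $G_\Lambda(x,y;E)$ with $G_\Lambda(x,y;0)$.

By Cramer's rule, $G_\Lambda(x,y;E)=F_1(V-E)/F_2(V-E)$. Here $F_1$ and $F_2$ are non-zero polynomials in $|\Lambda|$ variables, affine in each variable. We subtract $E$ from the variables one at a time. At the site $u$, either $\log|F_i|$ does not change, or it changes by $\log|1-E/(V(u)-r)|$ with a real $r$ independent of $V(u)$. Since $\rho$ is bounded, the expected modulus of this change is at most $C|E|\log(1/|E|)$. Thus
\[
\E\,\big|\log|G_\Lambda(x,y;E)|-\log|G_\Lambda(x,y;0)|\big|\le C|\Lambda|\,|E|\log(1/|E|)\le C\log\ell,
\]
and Markov's inequality completes the proof.
\end{proof}

\end{document}
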